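\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EHI}{\mathrm{EHI}}
\newcommand{\SmallEHI}{\mathrm{SmallEHI}}
\DeclareMathOperator{\tr}{tr}

\title{\textbf{A characterization of the elliptic Harnack inequality for general L\'evy processes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which L\'evy processes on $\R^d$, $d\ge2$, satisfy the scale-invariant elliptic Harnack inequality (EHI). Our main theorem says that EHI is equivalent to five explicit inequalities for the L\'evy triplet. We assume no symmetry, isotropy, unimodality, absolute continuity or scaling, and we allow a drift and a Gaussian part. We then work out the criterion for non-symmetric stable processes, for diffusions with arbitrary jumps, and for subordinated Brownian motions.
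\end{abstract}

\tableofcontents

\section{Introduction}

L\'evy processes are the constant-coefficient models in the theory of Markov processes with jumps. For a diffusion with constant coefficients, it is easy to decide whether non-negative harmonic functions obey the \textit{elliptic Harnack inequality} ($\EHI$, defined in Section \ref{ss:harm}). Once jumps are present, even the constant-coefficient problem is delicate.

Sufficient conditions are known for many classes of jump processes; see \cite{BL,KM,G,GK,CKW}. There are also counterexamples. They are found among symmetric stable processes \cite{BS,BC}, among isotropic unimodal processes \cite[Example 5.5]{GK}, and, as Malmquist and Murugan \cite{MM} discovered, among subordinated Brownian motions. The paper \cite{MM} asks for a necessary and sufficient condition in the last class. Behind this lies a broader question: \emph{which L\'evy processes satisfy the elliptic Harnack inequality?} We answer the broader question in every dimension $d\ge2$, and for symmetric processes in dimension one.

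Two earlier results are closest to ours. Bogdan and Sztonyk \cite[Theorem 3]{BS} proved that a non-degenerate symmetric stable process satisfies $\EHI$ exactly when its L\'evy measure satisfies a relative Kato condition. Their proof uses symmetry and exact scaling. Malmquist \cite{M} gave a sufficient condition for isotropic unimodal jump processes whose jump kernel is doubling. Our condition (H2) below plays the role of the relative Kato condition. Our division of scales into two kinds, and condition (H5), extend the hypothesis of the main theorem of \cite{M}.

For a general L\'evy process there are no pointwise Green function estimates to start from. The L\'evy measure may be singular, and the order of the generator may oscillate between $0$ and $2$ as the scale varies. For necessity, we apply $\EHI$ to exit and hitting probabilities, and use a weighted maximum principle to extract information on the L\'evy measure. For sufficiency, the main tool is a smoothing estimate in total variation (Lemma \ref{l:smooth}), which remains valid at order zero. Its proof is related to the frequency-localized maximum principles of \cite{WZ,L}, but it has to treat frequency bands of unbounded width. Measuring scales by jump intensity is an idea of Kassmann and Mimica \cite{KaM}. The functions $K$ and $L$ below are due to Pruitt \cite{P}, and we use them much as in \cite{GK}.

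We write $B(x,r)$ for the open Euclidean ball and $B_r:=B(0,r)$. The letter $e$ always denotes a unit vector. Let $U_r$ be the uniform probability density on $B_r$, so that $U_r*u(x)$ is the mean of $u$ over $B(x,r)$. We write $\P_x$ and $\E_x$ for the law and expectation of a process started at $x$, and $\tau_D:=\inf\{t\ge0:X_t\notin D\}$.

\subsection{L\'evy triplet}

Let $X$ be a c\`adl\`ag L\'evy process on $\R^d$ with triplet $(A,\nu,b)$, so that
\[
\E_0e^{i\xi\cdot X_t}=\exp\Big(t\Big[i\xi\cdot b-\tfrac12\xi\cdot A\xi+\int\big(e^{i\xi\cdot y}-1-i\xi\cdot y\,\one_{B_1}(y)\big)\nu(dy)\Big]\Big).
\]
We exclude deterministic motion, that is, the case $A=0$, $\nu=0$. For $r>0$, define
\begin{gather*}
\Sigma(r):=A+\int_{B_r}yy^T\nu(dy),\qquad b_r:=b+\int y\,(\one_{B_r}-\one_{B_1})(y)\,\nu(dy),\\
\Lambda_r(\xi):=\xi\cdot b_r+\tfrac12\xi\cdot A\xi+\int_{B_r}\big(e^{\xi\cdot y}-1-\xi\cdot y\big)\nu(dy).
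\end{gather*}
These are the covariance, mean and Laplace exponent of the process obtained by deleting all jumps of length at least $r$. Let
\begin{gather*}
K(r):=\frac{\tr\Sigma(r)}{r^2},\qquad L(r):=\nu(\R^d\setminus B_r),\qquad h(r):=K(r)+L(r),\\
\theta(r):=\frac{K(r)}{h(r)},\qquad a(r):=K(r)+\frac{|b_r|}{r},\qquad j_r(z):=\frac{\nu(B(z,r))}{|B_r|}.
\end{gather*}
Thus $\theta(r)$ is small when long jumps dominate the fluctuations at scale $r$. The averages $j_r$ take the place of the jump kernel, which need not exist.

\subsection{Harmonic functions and elliptic Harnack inequality}\label{ss:harm}

We use the definitions of \cite{MM}. A measurable $u:\R^d\to[0,\infty)$ is \textit{harmonic} on an open set $D$ if $u(x)=\E_xu(X_{\tau_V})$ for every open $V\Subset D$ and every $x\in V$. The process satisfies $\EHI$ if there are $C\ge1$ and $\kappa\in(0,1)$ such that, for every ball $B(x_0,r)$ and every such $u$ harmonic on it,
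\[
u(x)\le Cu(y)\qquad\text{for all }x,y\in B(x_0,\kappa r).
\]
It satisfies $\SmallEHI$ if this holds for all sufficiently small $r$. A chain of balls shows that the value of $\kappa$ is immaterial.

We call $u$ \textit{regular} on a ball $B$ if $u$ is bounded and non-negative on $\R^d$, and $u(x)=\E_xu(X_{\tau_B})$ on $B$. By the strong Markov property, we then have $u(x)=\E_xu(X_S)$ for every stopping time $S\le\tau_B$.

\subsection{Main result}

Throughout the paper, either $d\ge2$, or $d=1$ and $X$ is symmetric.

\begin{theorem}\label{t:main}
The process $X$ satisfies $\EHI$ if and only if there are $\delta\in(0,1)$ and $C_0\ge1$ such that the following hold for all $0<s\le r$, all $|z|\ge2r$ and all unit vectors $e$.
\begin{itemize}
\item[\rm(H1)] $e\cdot\Sigma(r)e\ge\delta\tr\Sigma(r)$.
\item[\rm(H2)] $j_s(z)\le C_0\big(h(s)/h(r)\big)^{1-\delta}j_r(z)$.
\item[\rm(H3)] If $\theta(r)>\delta$, then $\Lambda_r(\xi)\ge0$ whenever $|\xi|\ge C_0/r$.
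\item[\rm(H4)] If $\theta(r)\le\delta$ and $h(2s)\le(1+\delta)h(r)$, then $j_r(z)\le C_0\,j_s(z)$.
\item[\rm(H5)] If $\theta(r)\le\delta$, then $a(r)\le C_0\,\nu(B(2re,r))^{\delta}\,h(r)^{1-\delta}$.
\end{itemize}
The constants on either side of the equivalence depend only on $d$ and the constants on the other side. Likewise, $\SmallEHI$ is equivalent to the same conditions for all sufficiently small $r$.
\end{theorem}

Condition (H1) is uniform ellipticity, and (H2) limits how much $\nu$ can concentrate. Condition (H3) rules out one-sided motion and is automatic for symmetric processes. The last two conditions concern the scales at which long jumps dominate. There, (H4) forbids holes in $\nu$, and (H5) demands enough jumps of intermediate length in each direction.

The theorem does not extend to non-symmetric processes on the line, and we do not treat them. For instance, a stable subordinator satisfies $\EHI$, by the explicit formula for its overshoot, but it fails the criterion.

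Theorem \ref{t:main} rests on three propositions.

\begin{prop}\label{p:nec}
If $X$ satisfies $\EHI$, then for every sufficiently small $\delta>0$ there is a $C_0$ for which {\rm(H1)--(H5)} hold.
\end{prop}

\begin{prop}\label{p:sup}
Assume {\rm(H1)--(H5)}. There is $C=C(d,\delta,C_0)$ such that $u(x)\le C\,U_r*u(x)$ whenever $u$ is regular on a ball containing $B(x,r)$.
\end{prop}

\begin{prop}\label{p:inf}
Assume {\rm(H1)--(H5)}. There are $C,M\ge1$, depending only on $d,\delta,C_0$, such that $U_r*u(x)\le Cu(x)$ whenever $u$ is regular on a ball containing $B(x,Mr)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}]
Necessity is Proposition \ref{p:nec}. Conversely, assume (H1)--(H5), and let $u\ge0$ be harmonic on $B(x_0,R)$. Put $B=B(x_0,R/2)$ and $r=R/(4M)$. The functions $u_n(x):=\E_x(u\wedge n)(X_{\tau_B})$ are regular on $B$ and increase to $u$. For $x,y\in B(x_0,r/4)$, Propositions \ref{p:sup} and \ref{p:inf} give
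\[
u_n(x)\le C\,U_{r/2}*u_n(x)\le2^dC\,U_r*u_n(y)\le2^dC^2u_n(y).
\]
Letting $n\to\infty$ proves $\EHI$.

In the proofs of the three propositions, a conclusion at scale $r$ uses the hypothesis only at scales below a fixed multiple of $r$. The same proofs therefore give the statement about $\SmallEHI$.
\end{proof}

Section \ref{s:pre} collects estimates that hold for every L\'evy process. Proposition \ref{p:nec} is proved in Section \ref{s:nec}. Section \ref{s:smooth} contains the smoothing lemmas, and Section \ref{s:suff} deduces Propositions \ref{p:sup} and \ref{p:inf} from them. In Section \ref{s:ex}, we apply the criterion to specific processes.

\section{Preliminary results}\label{s:pre}

We use $\lesssim$, $\gtrsim$ and $\asymp$ for inequalities up to positive constants, and $c,C$ for constants that may change from line to line. In this section they depend only on $d$.

\subsection{Elementary inequalities}

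Since $h(r)=r^{-2}\tr A+\int(1\wedge|y|^2/r^2)\,\nu(dy)$, the function $h$ is positive, continuous and non-increasing. Both $r^2h(r)$ and $r^2K(r)$ are non-decreasing. For $s\le r$,
\begin{equation}\label{e:h}
\log\frac{h(s)}{h(r)}=2\int_s^r\theta(t)\frac{dt}t,\qquad \theta(s)\le(r/s)^2\theta(r).
\end{equation}
Put $H:=a+L\ge h$. From $|b_r-b_s|\le\min\{rL(s),r^2K(r)/s\}$ we get, for $s\le r$,
\begin{equation}\label{e:H}
H(r)\le2H(s),\qquad H(s)\le2(r/s)^2H(r),\qquad a(s)\le2(r/s)^2a(r).
\end{equation}
With $\ell(r):=\nu(B_r\setminus B_{r/2})\le4K(r)$, the definitions also give
\begin{equation}\label{e:a}
a(r)\le\tfrac12a(r/2)+2\ell(r).
\end{equation}

\subsection{Removing the long jumps}

Let $Y^r$ be $X$ with its jumps of length at least $r$ removed, and let $T_r$ be the time of the first such jump. Then $X=Y^r$ on $[0,T_r)$, and $T_r$ is exponential with rate $L(r)$. The process $Y^r$, the time $T_r$ and the jump made at $T_r$ are independent. Define
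\[
m(r):=\E_0\tau_{B_r},\qquad q(s,r):=\P_0(X_{\tau_{B_s}}\in B_r)\quad(s\le r).
\]
The estimate of $m$ below is Pruitt's \cite{P}; we include the short proof.

\begin{lemma}\label{l:exit}
Let $M>0$, and let $\sigma$ be the exit time of $Y^r$ from $B_{Mr}$. Then
\begin{equation}\label{e:exit}
\P_0(\sigma\le t)\le\frac{4ta(r)}{M\wedge M^2},\qquad a(r)\,\E_0\sigma\le4(M+1)^2,\qquad m(r)\asymp\frac1{H(r)}.
\end{equation}
Moreover, for $s\le r$,
\begin{equation}\label{e:q}
\frac{m(r)-m(s)}{m(2r)}\le q(s,r)\le\frac{4a(s)+L(s)-L(2r)}{L(s)}.
\end{equation}
\end{lemma}

\begin{proof}
The martingale $Y^r_t-tb_r$ has second moment $tr^2K(r)$. The first bound follows from Doob's inequality if $t|b_r|\le Mr/2$, and is trivial otherwise.

Let $S=\sigma\wedge n$, so that $|Y^r_S|\le(M+1)r$. Optional stopping gives $|b_r|\E_0S\le(M+1)r$. Dynkin's formula for $|x|^2$ gives $r^2K(r)\E_0S\le(M+1)^2r^2+2Mr|b_r|\E_0S$. These imply the second bound.

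Next, $\P_0(\tau_{B_r}\le t)\le tL(r)+4ta(r)$, so $m(r)\gtrsim1/H(r)$. On the other hand, $\tau_{B_r}$ is at most $T_{2r}$, and at most the exit time of $Y^{2r}$ from $B_r$. Hence $m(r)\le\min\{1/L(2r),9/a(2r)\}\lesssim1/H(r)$.

The strong Markov property gives $m(r)\le m(s)+q(s,r)m(2r)$. Finally, if $X_{\tau_{B_s}}\in B_r$, then either $Y^s$ leaves $B_s$ by time $T_s$, or the jump at $T_s$ is shorter than $2r$. The first event has probability at most $4a(s)\E_0T_s$, and the second has probability $1-L(2r)/L(s)$.
\end{proof}

\subsection{L\'evy system formula}

For a stopping time $S$ and a measurable $f\ge0$ with $f(\cdot,0)=0$, the L\'evy system formula reads
\begin{equation}\label{e:ls}
\E_x\sum_{t\le S}f(X_{t-},X_t-X_{t-})=\E_x\int_0^S\!\!\int f(X_t,w)\,\nu(dw)\,dt.
\end{equation}
We often combine it with an integration over the starting point. For example, let $F\ge0$ and $G_rF(x):=\E_x\int_0^{\tau_{B_r}}F(X_t)\,dt$. Since $B(x,r/4)\subseteq B_r\subseteq B(x,2r)$ for $x\in B_{r/2}$, translation invariance and Tonelli's theorem give
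\begin{equation}\label{e:avg}
m(r/4)\int_{B_{r/4}}F\le\int_{B_{r/2}}G_rF\le m(2r)\int_{B_r}F.
\end{equation}

\section{Proof of Proposition \ref{p:nec}}\label{s:nec}

In this section $X$ satisfies $\EHI$ with $\kappa=1/2$, and constants may depend on the Harnack constant. Put $\omega:=a/H$. For $\rho<R$, let $v_{\rho,R}(x)$ be the $\P_x$-probability that $X$ enters $\overline{B_\rho}$ before leaving $B_R$. This function is harmonic on $B_R\setminus\overline{B_\rho}$. By a chain of balls, its values on any smaller closed annulus are comparable, with a constant depending on the ratios of the radii. (For $d=1$ we use that it is even.)

\subsection{Motion in every direction}

\begin{lemma}\label{l:dir}
For each $\eps>0$ there are $c,\beta>0$ such that $\omega(r)\ge\eps$ implies:
\begin{itemize}
\item[\rm(a)] $v_{r,8r}(x)\ge c$ for $|x|=3r$;
\item[\rm(b)] $\Lambda_{16r}(\xi)\ge H(r)$ for $|\xi|\ge\beta/r$;
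\item[\rm(c)] $e\cdot\Sigma(16r)e\ge cr^2H(r)$ for all $e$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma$ be the exit time of $Y^r$ from $B_{3r}$. By Jensen's inequality and \eqref{e:exit},
\[
\P_0(\sigma<T_r)=\E_0\exp(-L(r)\sigma)\ge\exp(-64/\eps).
\]
On this event $X_{\tau_{B_{3r}}}$ lies in $\{3r\le|y|\le4r\}$. By a covering, $\P_0(X_{\tau_{B_{3r}}}\in B(w,r))\ge c$ for some $w$ in this annulus. Translating by $-w$ gives $v_{r,8r}(-w)\ge c$, and (a) follows by a chain of balls.

By (a), with $\P_0$-probability at least $c$, the process enters $\overline{B(3re,r)}$ before leaving $B(3re,8r)$. Up to that moment all its jumps are shorter than $16r$, and it has not left $B_{11r}$. Since $m(11r)\lesssim1/H(r)$, there is $N=N(\eps)$ such that
\[
\P_0\Big(\sup_{t\le N/H(r)}e\cdot Y_t^{16r}\ge2r\Big)\ge c/2 .
\]
Suppose $\xi=\lambda e/r$, $\lambda>0$, satisfies $\Lambda_{16r}(\xi)\le H(r)$. The maximal inequality for the martingale $\exp(\xi\cdot Y^{16r}_t-t\Lambda_{16r}(\xi))$ bounds the same probability by $\exp(N-2\lambda)$. This is impossible for large $\lambda$, which proves (b). Part (c) follows from
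\[
2H(r)\le\Lambda_{16r}(\beta e/r)+\Lambda_{16r}(-\beta e/r)\le\beta^2\exp(16\beta)\,r^{-2}\,e\cdot\Sigma(16r)e.\qedhere
\]
\end{proof}

If $\omega(r)<1/2$ then $L(r)\ge H(r)/2$. Otherwise (c) gives $h(r)\ge K(16r)\gtrsim H(r)$. Using (c) once more for the last assertion, we obtain
\begin{equation}\label{e:Hh}
H\asymp h,\qquad\theta\lesssim\omega,\qquad \omega(r)\ge\eps\ \Longrightarrow\ \theta(16r)\ge c(\eps).
\end{equation}

\subsection{Exit distributions}

Averaging the exit distribution over the starting point, as we do next, is also the idea behind the necessity proof in \cite[Section 5]{BS}.

\begin{lemma}\label{l:morrey}
Condition {\rm(H2)} holds for some $\delta$ and $C_0$. Furthermore,
\begin{equation}\label{e:rev}
j_r(z)\lesssim j_s(z)+q(s/2,5r)\,j_{20r}(z)\qquad\text{for }s\le r,\ |z|\ge21r.
\end{equation}
\end{lemma}

\begin{proof}
Fix $z$ and let $\Gamma=B(z,\eta)$, where $\eta>0$ is as small as we need. For $20\eta\le r<|z|-\eta$, put
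\[
u_r(x):=|\Gamma|^{-1}\P_x(X_{\tau_{B_r}}\in\Gamma),\qquad f(r):=u_r(0).
\]
By \eqref{e:ls}, $u_r=G_rF$ on $B_r$, where $F(y)=\nu(\Gamma-y)/|\Gamma|$. The integral $\int_{B_t}F$ is the mean of $\nu(B(w,t))$ over $w\in\Gamma$. By $\EHI$, $f(r)\asymp U_{r/2}*u_r(0)$. Hence \eqref{e:avg} yields
\begin{equation}\label{e:f}
j_{r/5}(z)\lesssim h(r)f(r)\lesssim j_{2r}(z).
\end{equation}
For $s\le r$, the strong Markov property gives
\begin{equation}\label{e:f2}
f(r)=f(s)+\E_0\big[u_r(X_{\tau_{B_s}});\,X_{\tau_{B_s}}\in B_r\big].
\end{equation}
In particular, $f$ is non-decreasing.

Suppose $h(s)\ge Mh(r)$ for a large constant $M$. Then $s\le r/2$, and $q(s,r/2)\ge c$ by \eqref{e:q}. Since $u_r\gtrsim f(r)$ on $B_{r/2}$, \eqref{e:f2} shows that $f(s)\le(1-c)f(r)$. As $h$ is continuous, we can iterate this to get $f(s)\lesssim(h(r)/h(s))^\delta f(r)$ for all $s\le r$, with some $\delta\in(0,1)$. For $s\le r/10$ and $|z|\ge2r$, it follows that
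\[
j_s(z)\lesssim h(s)f(5s)\lesssim h(s)\Big(\frac{h(r)}{h(s)}\Big)^{\delta}f(r/2)\lesssim\Big(\frac{h(s)}{h(r)}\Big)^{1-\delta}j_r(z).
\]
For $s>r/10$, (H2) is trivial.

On $B_{5r}$ we have $u_{5r}\le u_{10r}\lesssim f(10r)$. So \eqref{e:f2} gives $f(5r)\le f(s/2)+Cq(s/2,5r)f(10r)$, and \eqref{e:f} turns this into \eqref{e:rev}.
\end{proof}

\subsection{Scales at which long jumps dominate}

To absorb the last term of \eqref{e:rev}, we need a doubling property of $\nu$. Write $v_\rho:=v_{\rho/4,200\rho}(3\rho e_1/4)$, where $e_1=(1,0,\dots,0)$.

\begin{lemma}\label{l:flat}
There is $\gamma_0>0$ such that $\omega(600\rho)\le\gamma_0$ implies:
\begin{itemize}
\item[\rm(a)] $K(M\rho)\le C(M)K(44\rho)$ for $M\ge44$;
\item[\rm(b)] $\nu(B(z,\rho))\asymp h(\rho)v_\rho$ for $2\rho\le|z|\le100\rho$;
\item[\rm(c)] $\nu(B(z,M\rho))\le C(M)\,\nu(B(z,\rho))$ for $M\ge1$ and $|z|\ge(M+2)\rho$.
\end{itemize}
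\end{lemma}

\begin{proof}
Replacing $X$ by $X/\rho$, we may take $\rho=1$. Let $\gamma:=\omega(600)\le1/2$. By \eqref{e:q} and \eqref{e:H},
\[
q(1/2,10)\le q(1/2,300)\lesssim a(600)/L(600)\le2\gamma.
\]
The function $n(z):=\nu(B(z,1))$ is bounded on $\Omega:=\{|z|\ge2\}$. From \eqref{e:rev} with $r=2$ and $s=1$,
\begin{equation}\label{e:step}
n(z')\le C_1n(z)+C_1\gamma\sup_{B(z,40)}n\qquad\text{if }|z|\ge42,\ |z'-z|\le1.
\end{equation}

(a) Choose $\beta$ with $C_1e^{-\beta}\le1/4$, and then $\gamma_0$ with $C_1\gamma_0e^{40\beta}\le1/4$. Let $S:=\sup_\Omega n(z)e^{-\beta|z|}$. For $|z'|\ge43$, apply \eqref{e:step} with $z=z'-z'/|z'|$ to get $n(z')e^{-\beta|z'|}\le S/2$. Thus $S$ equals the supremum over $2\le|z|<43$, and
\begin{equation}\label{e:out}
n(z)\le n_*e^{\beta|z|}\quad\text{on }\Omega,\qquad\text{where }n_*:=\nu(B_{44}\setminus B_1)\lesssim K(44).
\end{equation}
This implies (a).

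(b) Let $v:=v_{1/4,200}$. Then $v\asymp v_1$ on $\{1/2\le|x|\le100\}$. For $1\le|w|<44$, a jump from $B(-w,1/8)$ with displacement in $B(w,1/8)$ lands in $B_{1/4}$. By \eqref{e:ls}, $v(-w)\ge m(1/8)\nu(B(w,1/8))$. A covering gives
\begin{equation}\label{e:nv}
n_*\lesssim h(1)v_1.
\end{equation}
For $x\in V:=\{100<|y|<200\}$, we stop at $\tau_V$ and use \eqref{e:ls}, \eqref{e:out} and \eqref{e:nv}:
\[
v(x)\le Cv_1+\P_x(X_{\tau_V}\in B_{1/2})\le Cv_1+m(400)\sup_Vn\lesssim v_1.
\]
So $v\lesssim v_1$ outside $B_{1/2}$, and $v=0$ outside $B_{200}$. Now let $2\le|z|\le100$, and stop at the exit from $B(-z,1/2)$:
\[
v_1\lesssim v(-z)\le Cv_1\,q(1/2,300)+m(1/2)\,n(z).
\]
If $\gamma_0$ is small, the first term on the right can be absorbed, so $h(1)v_1\lesssim n(z)$. The reverse bound follows from \eqref{e:out} and \eqref{e:nv}.

(c) By (b), after enlarging $C_1$, we have $n(z')\le C_1n(z)$ for $z,z'\in\Omega$ with $|z|<42$ and $|z'-z|\le1$. Adjust $\beta$ and $\gamma_0$ to the new $C_1$ as in (a). Fix $z_0\in\Omega$, and let $D(z)$ be the length of a shortest path in $\Omega$ from $z$ to $z_0$. (If $d=1$, replace $\Omega$ by its component containing $z_0$.) Put $S':=\sup_\Omega ne^{-\beta D}$.

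Given $z'\in\Omega$, choose $z$ on a shortest path with $D(z)=(D(z')-1)_+$, so that $|z-z'|\le1$. If $|z|\ge42$, then $B(z,40)\subseteq\Omega$ and $D\le D(z)+40$ on that ball. In all cases we obtain
\[
n(z')e^{-\beta D(z')}\le\max\{C_1n(z_0),S'/4\}+S'/4.
\]
Hence $S'\le2C_1n(z_0)$. If $|z_0|\ge M+2$, then $D\le M$ on $B(z_0,M)$, and (c) follows by a covering.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:nec}]
First we show that $K(2r)\lesssim K(r)$. If $\omega(r/16)\le\gamma_0$, this follows from Lemma \ref{l:flat}(a) with $\rho=r/9600$. Otherwise $\theta(r)\ge c$ by \eqref{e:Hh}, and $K(2r)\le h(r)\lesssim K(r)$.

Thus $\theta(2r)\asymp\theta(r)$. With \eqref{e:Hh}, this gives two facts for each fixed $M>0$, uniformly in $r$. If $\theta(r)$ is small enough, then $\omega(Mr)$ is as small as we wish. If $\theta(r)$ is bounded below, then so is $\omega(Mr)$.

By Lemma \ref{l:dir} at scale $r/16$, (H3) holds for every $\delta$, with $C_0$ depending on $\delta$. The same lemma gives (H1) at all scales with $\theta(r)\ge\eps$, with a constant depending on $\eps$. Condition (H2) was proved in Lemma \ref{l:morrey}. All conditions except (H3) become weaker as $\delta$ decreases, so it remains to prove each of (H1), (H4) and (H5) for some $\delta$. Fix $\theta_1\in(0,1/16]$ so small that Lemma \ref{l:flat} applies with $\rho=r/16$ whenever $\theta(r)\le\theta_1$.

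\textit{Proof of} (H4). Let $\delta\le\theta_1$, let $r,s,z$ be as in (H4), and put $\rho=r/16$. Lemma \ref{l:flat}(c) gives $j_r(z)\lesssim j_{20\rho}(z)\lesssim j_\rho(z)$, which settles the case $s\ge\rho$. If $s<\rho$, then \eqref{e:h} gives $\int_{2s}^{4s}\theta(t)\,dt/t\le\delta$, and hence $\theta\lesssim\delta$ on $[s/2,2s]$. Therefore $\omega(s/2)\to0$ uniformly as $\delta\to0$, and
\[
(1-\delta)h(r)\le L(r)\le L(10\rho)\le L(s/2)\le h(s/2)\le(1+C\delta)h(r).
\]
By \eqref{e:q}, $q(s/2,5\rho)\to0$ uniformly as $\delta\to0$. For small $\delta$, the last term in \eqref{e:rev} at scale $\rho$ can be absorbed. This gives $j_\rho(z)\lesssim j_s(z)$.

\textit{Proof of} (H1) \textit{and} (H5). Whenever $\theta(r)\le\theta_1$, Lemma \ref{l:flat}(b) yields
\begin{equation}\label{e:shell}
\ell(r/2)\asymp\ell(r)\asymp h(r)v_{r/16}\lesssim\nu(B(2re,r)),\qquad\int_{B_r\setminus B_{r/2}}(e\cdot y)^2\nu(dy)\gtrsim r^2\ell(r).
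\end{equation}
If also $\theta(r)\ge\theta_1/4$, then $v_{r/16}\ge c$ by Lemma \ref{l:dir}(a), so $\ell(r)\gtrsim h(r)$.

Fix $r$ with $\theta(r)\le\theta_1$. Let $r_k=2^{-k}r$, and let $k_0\le\infty$ be the first $k$ with $\theta(r_k)>\theta_1$. For finite $k\le k_0$, we have $\theta\le1/4$ on $[r_k,r]$, so $h(r_k)\le2^{k/2}h(r)$ by \eqref{e:h}.

The matrix $\Sigma(r)$ is the sum of $\Sigma(r_k)$ and the contributions of $k$ dyadic shells. Each shell is uniformly elliptic in the sense of (H1), by \eqref{e:shell}. If $k_0<\infty$, so is $\Sigma(r_{k_0})$. If $k_0=\infty$, then $\tr\Sigma(r_k)\le r_k^2h(r_k)\to0$. This proves (H1).

By \eqref{e:a} and \eqref{e:shell}, there is $C_2>1$ such that $\ell(r_k)\le C_2^k\ell(r)$ and $a(r)\le2^{-k}a(r_k)+C_2^k\ell(r)$ for finite $k\le k_0$. Since $a\lesssim h$,
\begin{equation}\label{e:opt}
a(r)\lesssim2^{-k/2}h(r)+C_2^k\ell(r)
\end{equation}
for these $k$. If $k_0<\infty$, then $\theta(r_{k_0-1})\in[\theta_1/4,\theta_1]$. In that case $a(r_{k_0})\lesssim h(r_{k_0-1})\lesssim\ell(r_{k_0-1})$, and so $a(r)\lesssim C_2^{k_0}\ell(r)$. Thus \eqref{e:opt} holds for every $k\ge0$. Optimizing over $k$ gives $a(r)\lesssim\ell(r)^\delta h(r)^{1-\delta}$ for some $\delta>0$. By \eqref{e:shell}, this implies (H5).
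\end{proof}

\section{Smoothing lemmas}\label{s:smooth}

In this section and the next we assume (H1)--(H5), and constants depend on $d,\delta,C_0$. We write $\|\cdot\|$ for the total variation norm, which is the $L^1$ norm for functions.

\begin{lemma}\label{l:basic}
{\rm(a)} Let $\theta(r)\le\delta$ and $M\ge1$. If $|z|,|z'|\ge2r$ and $|z-z'|\le Mr$, then
\[
j_r(z')\asymp j_r(z)\asymp j_{r/2}(z),\qquad\nu(B(z,Mr)\setminus B_{2r})\lesssim r^dj_r(z),
\]
with constants that also depend on $M$.

{\rm(b)} For all $r$, we have $K(2r)\asymp K(r)>0$, $a(2r)\asymp a(r)$ and $a(r)\lesssim\theta(r)^\delta h(r)$.

{\rm(c)} If $h$ is bounded, then $\nu$ is finite and absolutely continuous.
\end{lemma}

\begin{proof}
(a) Condition (H4) applies with $s=r/2$. So for $|z-z'|\le r/2$, we have $\nu(B(z',r/2))\le\nu(B(z,r))\lesssim\nu(B(z,r/2))$. Iterate this along a path in $\{|y|\ge2r\}$, using symmetry if $d=1$. The last bound follows by a covering.

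(b) If $\theta(r)\le\delta$, then (a) gives $\nu(B_{8r}\setminus B_{2r})\lesssim\nu(B(2re,r))\lesssim K(4r)$. If $\theta(r)>\delta$, then $K(8r)\le h(r)\lesssim K(r)$. Either way $K(8r)\lesssim K(4r)$. If $K(4r)=0$, then (a) forces $\nu=0$, and also $A=0$; this case was excluded. The doubling of $a$ follows from \eqref{e:H} and \eqref{e:a}. The last bound follows from (H5) when $\theta(r)\le\delta$. When $\theta(r)>\delta$ and $b_r\neq0$, take $\xi=-C_0b_r/(r|b_r|)$ in (H3) to get $|b_r|/r\lesssim K(r)$.

(c) Finiteness is clear. By (H2), $\limsup_{s\to0}j_s(z)<\infty$ at every $z\ne0$, so $\nu$ has no singular part.
\end{proof}

For $R\in(0,\infty]$, let $Q^R_t$ be the law of $Y^R_t$ under $\P_0$, where $Y^\infty:=X$ and $L(\infty):=0$. Let $K_R,h_R,\theta_R$ be the functions $K,h,\theta$ of the process $Y^R$. On $(0,R]$ we have $h_R=h-L(R)$ and $\theta_R\ge\theta$, while $\theta_R=1$ on $[R,\infty)$. Since $K_R(s)=s^{-2}\tr\Sigma(s\wedge R)$, we have $K_R(2s)\asymp K_R(s)$ and $\theta_R(2s)\asymp\theta_R(s)$, uniformly in $R$.

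Fix a real, even Schwartz function $\varphi$ whose Fourier transform equals $1$ on $B_{1/2}$ and vanishes outside $B_1$. Put $\varphi_s:=s^{-d}\varphi(\cdot/s)$.

\begin{lemma}\label{l:smooth}
For all $R\in(0,\infty]$ and $s,t>0$,
\begin{equation}\label{e:smooth}
\|Q_t^R-Q_t^R*\varphi_s\|\le C\exp(-cth_R(s)).
\end{equation}
Consequently, for each $\eta>0$ there is $N(\eta)\ge1$ such that
\begin{equation}\label{e:tv}
\|Q^R_t-Q^R_t*U_s\|\le\eta\qquad\text{whenever }th_R(s)\ge N(\eta).
\end{equation}
\end{lemma}

\begin{proof}
We claim that for every $s$, the bound
\begin{equation}\label{e:band}
\|Q^R_t*\psi\|\lesssim\exp(-cth_R(s)),\qquad\psi:=\varphi_{s'}-\varphi_s,
\end{equation}
holds either for some $s'\le s/2$ with $h_R(s')\ge(1+c)h_R(s)$, or else for all $s'\le s/2$.

Granting this, iterate the map $s\mapsto s'$, stopping if the second alternative occurs. For $th_R(s)\ge1$, we obtain arbitrarily small $s_*$ with
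\[
\|Q_t^R*(\varphi_{s_*}-\varphi_s)\|\lesssim\sum_{k\ge0}\exp\big(-c(1+c)^kth_R(s)\big)\lesssim\exp(-cth_R(s)).
\]
Total variation is lower semicontinuous under weak convergence, so \eqref{e:smooth} follows as $s_*\to0$. For $th_R(s)<1$ it is trivial. For $M\ge1$, we have $\|\varphi_{Ms}-\varphi_{Ms}*U_s\|\lesssim1/M$ and $h_R(Ms)\ge h_R(s)/M^2$. Hence \eqref{e:smooth} at scale $Ms$ gives \eqref{e:tv}.

To prove the claim, fix $M\ge2\vee4\|\nabla\varphi\|$ so large that $\|U_{M/2}-U_{M/2}*\varphi_2\|\le1/4$, and put $\rho:=Ms$. By the doubling of $\theta_R$ and \eqref{e:h}, there is $\eps>0$ such that $\theta_R(s)<\eps$ implies
\begin{equation}\label{e:quiet}
\theta_R\le\delta/2\ \text{ on }[s/(2M),10\rho],\qquad h_R(s/(2M))\le(1+\delta/2)h_R(\rho).
\end{equation}

\textit{Case 1: $\theta_R(s)\ge\eps$.} Take $s'=s/2$. Then $h_R(s')\ge(1+c)h_R(s)$ by \eqref{e:h}. The measure $Q_t^R$ is the convolution of a probability measure and the law with Fourier transform $e^{-t\Psi}$, where
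\[
\Psi(\xi)=\tfrac12\xi\cdot A\xi+\int_{B_{s'\wedge R}}(1-e^{i\xi\cdot y}+i\xi\cdot y)\,\nu(dy).
\]
On the support of $\widehat\psi$ we have $1/(2s)\le|\xi|\le2/s$. There, (H1) gives
\[
\operatorname{Re}\Psi(\xi)\ge\tfrac14\,\xi\cdot\Sigma(s'\wedge R)\xi\gtrsim K_R(s),
\]
and derivatives of $\Psi$ of order $k\ge1$ are $O(s^kK_R(s))$. The function $\xi\mapsto(e^{-t\Psi}\widehat\psi)(\xi/s)$ is supported in $\overline{B_2}$, and its derivatives up to order $2d$ are therefore $O(\exp(-ctK_R(s)))$. The $L^1$ norm of its inverse Fourier transform obeys the same bound. This is \eqref{e:band}.

\textit{Case 2: $\theta_R(s)<\eps$.} By \eqref{e:quiet}, $R>10\rho$ and $\theta(\rho)\le\delta$. If possible, choose $s'$ with $h_R(s'/M)=(1+\delta)h_R(\rho)$. Then $s'<s/2$, and by both parts of \eqref{e:h},
\[
\log\frac{1+\delta}{1+\delta/2}\le2\int_{s'/M}^s\theta_R(y)\frac{dy}y\lesssim\int_{s'}^s\theta_R(y)\frac{dy}y.
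\]
So $h_R(s')\ge(1+c)h_R(s)$. If no such $s'$ exists, let $s'\le s/2$ be arbitrary. In both situations, $s'':=s'/(2M)$ satisfies $h(2s'')\le(1+\delta)h(\rho)$. Hence (H4) applies to the radii $s''\le\rho$.

Let $\mathcal V:=\{g*\psi:g\text{ real and bounded}\}$, with the supremum norm. Let $\pi$ be the restriction of $\nu$ to $B_R\setminus B_{2\rho}$. Its mass is $\lambda=(1-\theta_R(2\rho))h_R(2\rho)\gtrsim h_R(s)$. We show that
\begin{equation}\label{e:gap}
\int(1-f)\,d\pi\ge c\lambda\qquad\text{for all }f\in\mathcal V\text{ with }|f|\le1.
\end{equation}
Since $f*\varphi_{2s}=0$, the choice of $M$ gives $|U_{\rho/2}*f|\le1/4$. So for every $z$, the set $W_z:=\{w\in B(z,\rho/2):f(w)\le1/2\}$ has measure at least $|B_{\rho/2}|/6$. Since $f=f*\varphi_{s'/2}$, we have $|\nabla f|\le2\|\nabla\varphi\|/s'$. Thus $1-f\ge1/4$ on $B(w,s'')$ for each $w\in W_z$. For $|z|\ge3\rho$, Tonelli's theorem, (H4) and Lemma \ref{l:basic}(a) now give
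\[
\int_{B(z,\rho)}(1-f)\,d\nu\ge\frac14\int_{W_z}j_{s''}(w)\,dw\gtrsim\rho^dj_\rho(z)\gtrsim\nu(B(z,3\rho)\setminus B_{2\rho}).
\]
Integrate over $Z:=\{3\rho\le|z|\le R-\rho\}$. The left side becomes at most $|B_\rho|\int(1-f)\,d\pi$. The right side becomes at least $c\rho^d\lambda$, because $|Z\cap B(y,3\rho)|\gtrsim\rho^d$ for all $y\in B_R\setminus B_{2\rho}$. This proves \eqref{e:gap}.

Apply \eqref{e:gap} to all translates of $\pm f$. We find that the operator $f\mapsto\int f(\cdot+y)\,\pi(dy)$, which preserves $\mathcal V$, has norm at most $(1-c)\lambda$ on $\mathcal V$. By duality, the compound Poisson law $\Pi_t=e^{-\lambda t}\sum_kt^k\pi^{*k}/k!$ satisfies $\|\Pi_t*\psi\|\le2\|\varphi\|e^{-c\lambda t}$. Since $Q_t^R$ is the convolution of $\Pi_t$ and a probability measure, \eqref{e:band} follows.
\end{proof}

The next lemma takes the place of an upper bound on the Green function.

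\begin{lemma}\label{l:pot}
Let $F\ge0$ be bounded and measurable, with $U_s*F\le J(h(s)/h(r))^{1-\delta}$ for all $s\le r$. If $h$ is bounded, assume also that $F$ is lower semicontinuous. Then for $N\ge1$,
\[
\int_0^{N/h(r)}\E_0F(X_t)\,dt\lesssim\frac{NJ}{h(r)}.
\]
\end{lemma}

\begin{proof}
Let $s_0=r$, and choose $s_k$ with $h(s_k)=2^kh(r)$ for as long as this is possible. Put $F_k:=\varphi_{s_k}*F$. We have $|\varphi|\le U_1*w$ for the integrable function $w(y)=\sup_{B(y,1)}|\varphi|$, so $|F_k|\lesssim2^{k(1-\delta)}J$. If the sequence ends at $s_l$, put $F_{l+1}:=F$; lower semicontinuity gives the same bound for $k=l+1$. If it does not end, then $\E_0F_k(X_t)\to\E_0F(X_t)$ for each $t>0$, by \eqref{e:smooth}.

Since $(F_{k+1}-F_k)*\varphi_{2s_k}=0$, \eqref{e:smooth} with $R=\infty$ gives, in both cases,
\[
\E_0F(X_t)\lesssim J+J\sum_{k\ge0}2^{k(1-\delta)}\exp(-c2^kth(r)).
\]
Integrate in $t$ and use $\sum_k2^{-k\delta}<\infty$.
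\end{proof}

\section{Proofs of Propositions \ref{p:sup} and \ref{p:inf}}\label{s:suff}

By translation invariance, it suffices to prove both propositions at $x=0$.

\subsection{The upper bound}

\begin{proof}[Proof of Proposition \ref{p:sup}]
Let $u$ be regular on a ball containing $B_\rho$. We first show that for every $\eta>0$,
\begin{equation}\label{e:pre}
u(0)\le2\eta\sup_{B_\rho}u+C(\eta)\rho^{-d}\int_{B_\rho}u.
\end{equation}
Write $\rho=(M+4)r$, where $M\ge4$ will be chosen in terms of $\eta$. Let
\[
F(y):=\int_{|w|\ge4r}u(y+w)\,\nu(dw),\qquad\widetilde F(y):=\int_{|w|\ge2r}u(y+w)\,\nu(dw).
\]
For $s\le r$, Tonelli's theorem and (H2) give
\[
U_s*F(y)\le\int_{|z|\ge3r}u(y+z)j_s(z)\,dz\le C_0\Big(\frac{h(s)}{h(r)}\Big)^{1-\delta}U_r*\widetilde F(y).
\]
Let $|y|<(M+1)r$ and $x\in B(y,2r)$. Any jump of length at least $2r$ takes $X$ out of $B(x,r)$. So \eqref{e:ls} gives $u(x)\ge\E_0\int_0^{\tau_{B_r}}\widetilde F(x+X_t)\,dt$. Integrating over $x$,
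\[
m(r)\int_{B(y,r)}\widetilde F\le\int_{B(y,2r)}u .
\]
Also $m\asymp1/h$, by \eqref{e:exit} and Lemma \ref{l:basic}(b). Hence $F\one_{B_{Mr}}$ satisfies the hypotheses of Lemma \ref{l:pot} with $J=Ch(r)r^{-d}\int_{B_\rho}u$. (If $h$ is bounded, $F$ is continuous by Lemma \ref{l:basic}(c).)

Let $t=N(\eta)/h(r)$ and $T=T_{4r}$, and let $\sigma$ be the exit time of $Y^{4r}$ from $B_{Mr}$. Stop $X$ at $T\wedge t\wedge\sigma$, and split according to which time comes first. Using \eqref{e:ls} for the jump at $T$, we get
\[
u(0)\le\int_0^t\E_0(F\one_{B_{Mr}})(X_{t'})\,dt'+\E_0(u\one_{B_{Mr}})(X_t)+\P_0(\sigma\le t)\sup_{B_\rho}u.
\]
The first term is at most $CN(\eta)r^{-d}\int_{B_\rho}u$, by Lemma \ref{l:pot}. The second is at most $\eta\sup_{B_\rho}u+|B_r|^{-1}\int_{B_\rho}u$, by \eqref{e:tv}. By \eqref{e:exit}, $\P_0(\sigma\le t)\le CN(\eta)/M$, which is at most $\eta$ for large $M$. This proves \eqref{e:pre}.

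A standard absorption argument finishes the proof. Let $S:=\sup_{x\in B_\rho}(\rho-|x|)^du(x)<\infty$. Applying \eqref{e:pre} on $B(x,(\rho-|x|)/2)$ gives $S\le2^{d+1}\eta S+2^dC(\eta)\int_{B_\rho}u$. With $\eta=2^{-d-2}$, we conclude that $\rho^du(0)\le S\lesssim\int_{B_\rho}u$.
\end{proof}

\subsection{The lower bound when long jumps dominate}

The following observation converts total variation estimates into pointwise ones. Let $Z$ be a L\'evy process started at $0$, and let $g$ be a probability density. Let $\mu$ be the minimum of the measures $g\,dx$ and $\P(Z_t\in\cdot\,,\ \sup_{[0,t]}|Z|<D)$. By independence of increments, and since $g*g-\mu*\mu=(g+\mu)*(g-\mu)$,
\begin{equation}\label{e:two}
\P\Big(Z_{2t}\in\cdot\,,\ \sup_{[0,2t]}|Z|<2D\Big)\ \ge\ \mu*\mu\ \ge\ g*g-2g*(g-\mu).
\end{equation}

\begin{lemma}\label{l:low1}
There is $\eps\in(0,\delta)$ such that the conclusion of Proposition \ref{p:inf} holds at all scales with $\theta(r)\le\eps$.
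\end{lemma}

\begin{proof}
Let $k:=\lceil1/\delta\rceil$ and $M:=8k+14$, and let $u$ be regular on a ball containing $B_{Mr}$. Put $Y=Y^{4r}$, $T=T_{4r}$, $\lambda=L(4r)$ and $\alpha=a(r)/h(r)$. By Lemma \ref{l:basic}(b), for small $\eps$ we have
\[
0<\alpha\lesssim\eps^\delta,\qquad\lambda\asymp h(r),\qquad a(4r)\lesssim\alpha h(r).
\]
Define $J:=\int_{|z|\ge10r}u(z)j_r(z)\,dz<\infty$. It suffices to prove that
\begin{equation}\label{e:J}
r^{-d}\int_{B_{10r}}u\lesssim\frac J{h(r)}\lesssim u(0).
\end{equation}

\textit{First inequality.} Let $\sigma$ be the exit time of $Y$ from $B_{8kr}$. To leave this ball, $Y$ must complete $k$ successive exits from balls of radius $4r$ centered at its current position. By \eqref{e:exit}, the strong Markov property and the lack of memory of $T$,
\[
\P_0(\sigma<T)\le(4a(4r)/\lambda)^k\lesssim\alpha^k.
\]
Integrate the identity $u(x)=\E_0u(x+X_{\sigma\wedge T})$ over $x\in B_{10r}$. By \eqref{e:ls} and Tonelli's theorem,
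\begin{equation}\label{e:int}
\int_{B_{10r}}u\le\frac1\lambda\int u(z)\,\nu(B(z,Mr)\setminus B_{4r})\,dz+C\alpha^k\int_{B_{Mr}}u.
\end{equation}
By Lemma \ref{l:basic}, $\nu(B(z,Mr)\setminus B_{4r})$ is at most $Cr^dj_r(z)$ for $|z|\ge10r$, and at most $CK(r)\le C\alpha h(r)$ for $|z|<10r$. By (H5) and Lemma \ref{l:basic}(a),
\[
\alpha^k\lesssim\alpha^{1/\delta}\lesssim r^dj_r(z)/h(r)\qquad\text{for }10r\le|z|<Mr.
\]
So the right side of \eqref{e:int} is at most $Cr^dJ/h(r)+C\alpha\int_{B_{10r}}u$. For small $\eps$ the last term can be absorbed.

\textit{Second inequality.} Let $F(y):=\one_{B_{4r}}(y)\int_{|y+w|\ge10r}u(y+w)\,\nu(dw)$, and now let $\sigma$ be the exit time of $Y$ from $B_{2r}$. By \eqref{e:ls},
\begin{equation}\label{e:u0}
u(0)\ge\E_0\int_0^{\sigma\wedge T}F(Y_t)\,dt=\int_0^\infty e^{-\lambda t}\,\E_0[F(Y_t);\sigma>t]\,dt.
\end{equation}
For $s\le r$, the function $U_s*F$ vanishes outside $B_{5r}$. It satisfies
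\[
U_s*F(y)\le\int_{|z|\ge10r}u(z)j_s(z-y)\,dz,
\]
with equality on $B_{3r}$. Suppose that $h(s)\le(1+\delta)h(r)$. Then (H2), (H4) and Lemma \ref{l:basic}(a) give $j_s(z-y)\asymp j_r(z)$ for $|y|<5r$ and $|z|\ge10r$. Therefore
\begin{equation}\label{e:UF}
U_s*F\le C_3J\ \text{ on }\R^d,\qquad U_s*F\ge c_3J\ \text{ on }B_{3r}.
\end{equation}

If $h<(1+\delta)h(r)$ everywhere, then $F$ is continuous on $B_{4r}$ by Lemma \ref{l:basic}(c). Letting $s\to0$ gives $F\ge c_3J$ on $B_{3r}$. Since $\E_0(\sigma\wedge T)\ge m(r)$, \eqref{e:u0} completes the proof in this case.

Otherwise, choose $s<r$ with $h(s)=(1+\delta)h(r)$, so that $h_{4r}(s)\ge\delta h(r)$. Fix $\eta>0$ with $(1-\eta)c_3-4\eta C_3\ge c_3/2$. Let $t_0:=N(\eta)/(\delta h(r))$. By \eqref{e:exit}, if $\eps$ is small, then $\sup_{[0,4t_0]}|Y|<r$ with probability at least $1-\eta$.

For $t\in[t_0,2t_0]$, apply \eqref{e:two} with $Z=Y$, $D=r$ and $g=Q_t^{4r}*U_s$. By \eqref{e:tv}, $g-\mu$ has mass at most $2\eta$. Both terms on the right of \eqref{e:two} contain $U_s$ as a convolution factor, so \eqref{e:UF} gives
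\[
\E_0[F(Y_{2t});\sigma>2t]\ge(1-\eta)c_3J-4\eta C_3J\ge c_3J/2.
\]
Since $\lambda t_0\asymp1$, \eqref{e:u0} yields $u(0)\gtrsim J/h(r)$.
\end{proof}

\subsection{The lower bound at the remaining scales}

\begin{proof}[Proof of Proposition \ref{p:inf}]
By Lemma \ref{l:low1}, we may assume $\theta(r)>\eps$. We claim that there are $R\in\{r,3r\}$ and a constant $\beta$ such that $\Lambda_R(\xi)\ge0$ for $|\xi|\ge\beta/R$. If $\theta(r)>\delta$, this is (H3). Otherwise (H5) gives $\nu(B(2re,r))\gtrsim h(r)$ for all $e$. Since $e\cdot y>r$ and $|y|<3r$ on this ball,
\[
\Lambda_{3r}(\lambda e/r)\ge h(r)\big[c(\exp\lambda-1-\lambda)-C\lambda\big]\ge0
\]
for all large $\lambda$, as claimed.

Rescale space and time so that $R=1$ and $h(1)=1$, and put $Y=Y^1$. By (H1) and Lemma \ref{l:basic}(b), the eigenvalues of $\Sigma(1)$ are comparable to $1$, and $|b_1|\lesssim1$. Since $\Lambda_1(0)=0$, the function $\Lambda_1$ has a global minimum at some $\xi$ with $|\xi|\le\beta$.

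Let $\widetilde\P$ be the Esscher transform of the law of $Y$, with density $\exp(\xi\cdot Y_t-t\Lambda_1(\xi))$ on paths up to time $t$ (see \cite[Section 33]{S}). Under $\widetilde\P$, $Y$ is a L\'evy process with Gaussian part $A$, L\'evy measure $e^{\xi\cdot y}\one_{B_1}(y)\nu(dy)$ and mean $\nabla\Lambda_1(\xi)=0$. Its covariance matrix $\widetilde\Sigma$ has eigenvalues comparable to $1$.

The law $\widetilde Q_t$ of $Y_t$ under $\widetilde\P$ is the convolution of $Q^1_{t\exp(-\beta)}$ and a probability measure. So \eqref{e:smooth} gives
\begin{equation}\label{e:tilt}
\|\widetilde Q_t-\widetilde Q_t*\varphi\|\lesssim e^{-ct}.
\end{equation}
Write $\exp(-t\widetilde\Psi)$ for the Fourier transform of $\widetilde Q_t$. For $|\zeta|\le1$ we have $\operatorname{Re}\widetilde\Psi(\zeta)\gtrsim|\zeta|^2$ and $\widetilde\Psi(\zeta)=\frac12\zeta\cdot\widetilde\Sigma\zeta+O(|\zeta|^3)$. Let $g_t$ be the centered Gaussian density with covariance $t\widetilde\Sigma$. Fourier inversion gives, for $t\ge1$,
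\begin{equation}\label{e:clt}
\sup|\widetilde Q_t*\varphi-g_t|\lesssim\int t|\zeta|^3e^{-ct|\zeta|^2}d\zeta+\int_{|\zeta|\ge1/2}e^{-ct|\zeta|^2}d\zeta\lesssim t^{-(d+1)/2}.
\end{equation}

Fix $\eta>0$ so small that $g_t*g_t-2\eta\sup g_t\ge ct^{-d/2}$ on $B_1$ for all $t\ge1$. By Doob's inequality, there is $M'$ such that both $\widetilde\P(\sup_{[0,t]}|Y|\ge M'\sqrt t)$ and $\int_{|y|\ge M'\sqrt t}g_t$ are at most $\eta/3$, for every $t$. By \eqref{e:tilt} and \eqref{e:clt}, we can fix a constant $t\ge1$ such that $|\widetilde Q_t-g_t|(B_{M'\sqrt t})\le\eta/3$.

Apply \eqref{e:two} under $\widetilde\P$, with $g=g_t$ and $D=M'\sqrt t$. The mass of $g-\mu$ is at most $\eta$, so
\[
\widetilde\P\Big(Y_{2t}\in dy,\ \sup_{[0,2t]}|Y|<2D\Big)\ge c\,dy\qquad\text{on }B_1.
\]
On $\{|Y_{2t}|<1\}$, the density $\exp(-\xi\cdot Y_{2t}+2t\Lambda_1(\xi))$ of $\P_0$ with respect to $\widetilde\P$ is bounded below, since $\Lambda_1(\xi)\ge\xi\cdot b_1\ge-C$. So the same bound holds under $\P_0$. Also, $T_1$ is independent of $Y$, and $\P_0(T_1>2t)\ge e^{-2t}$. If $u$ is regular on a ball containing $B_{2D}$, we conclude that
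\[
u(0)\ge\E_0[u(X_{2t});\,2t<\tau_{B_{2D}}]\gtrsim\int_{B_1}u .
\]
As $r\le R\le3r$, this proves the proposition.
\end{proof}

\section{Specific processes}\label{s:ex}

When we use the necessity of (H1)--(H5) below, Proposition \ref{p:nec} lets us take $\delta$ as small as we wish. Two of the applications involve the condition
\begin{equation}\label{e:M}
\nu(B(z,s))\le C(s/r)^\gamma\,\nu(B(z,r))\qquad\text{for }0<s\le r\le|z|/2.
\end{equation}

\subsection{Stable processes without symmetry}

The next corollary extends the characterization in \cite{BS} to non-symmetric processes.

\begin{corollary}\label{c:stable}
Let $d\ge2$, and let $X$ be strictly $\alpha$-stable with $0<\alpha<2$. Then $\EHI$ holds if and only if both of the following are true.
\begin{itemize}
\item[\rm(i)] Condition \eqref{e:M} holds for some $\gamma>d-\alpha$.
\item[\rm(ii)] If $\alpha\ge1$, then $\nu$ is not carried by a hyperplane $\{e\cdot y=0\}$. If $\alpha<1$, then $\nu$ is not carried by a half-space $\{e\cdot y\le0\}$.
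\end{itemize}
\end{corollary}

\begin{proof}
By scaling, $h(r)=h(1)r^{-\alpha}$, $\theta\equiv\alpha/2$ and $\Lambda_r(\xi/r)=r^{-\alpha}\Lambda_1(\xi)$. For $\delta<\alpha/2$, conditions (H4) and (H5) are void. Condition (H2) amounts to (i), and (H1) says that $\nu$ is not carried by a hyperplane. Assume (H1), and consider (H3).

By convexity, $\Lambda_1(\lambda e)/\lambda$ is non-decreasing in $\lambda>0$. If $\nu(\{e\cdot y>0\})>0$, it tends to $\infty$. Otherwise it tends to $e\cdot b_1+\int_{B_1}|e\cdot y|\,\nu(dy)$, which is infinite when $\alpha\ge1$. So under (ii), the open sets $\{e:\Lambda_1(\lambda e)>0\}$ increase to the whole sphere, and (H3) follows by compactness. Conversely, suppose $\alpha<1$ and $\nu(\{e\cdot y>0\})=0$. Strict stability gives $\Lambda_1(\lambda e)=\int_{B_1}(\exp(\lambda e\cdot y)-1)\,\nu(dy)<0$ for all $\lambda>0$, so (H3) fails.
\end{proof}

\subsection{Diffusions with arbitrary jumps}

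\begin{corollary}
Let $d\ge2$ and $A\ne0$. Then $\SmallEHI$ holds if and only if $A$ is invertible and, for some $\gamma>d-2$, \eqref{e:M} holds for all sufficiently small $r$.
\end{corollary}

\begin{proof}
As $r\to0$, dominated convergence gives $\Sigma(r)\to A$, $r^2h(r)\to\tr A$, $\theta(r)\to1$ and $r|b_r|\to0$. So at small scales (H1) means that $A$ is invertible, (H2) is \eqref{e:M}, and (H4) and (H5) are void. If $A$ is invertible, (H3) follows from $\Lambda_r(\xi)\ge\xi\cdot b_r+\frac12\xi\cdot A\xi$.
\end{proof}

\subsection{Subordinated Brownian motions}

A L\'evy process is \textit{isotropic unimodal} if it is invariant under all orthogonal maps and $\nu(dy)=j(|y|)\,dy$ with $j$ non-increasing. This class contains all subordinated Brownian motions, so the following special case answers the question of \cite{MM}.

\begin{corollary}
An isotropic unimodal L\'evy process on $\R^d$, $d\ge1$, satisfies $\EHI$ if and only if there are $\delta\in(0,1)$ and $C$ such that, whenever $\theta(r)\le\delta$,
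\[
j(t)\le Cj(t+r)\ \text{ for all }t\ge r,\qquad\text{and}\qquad K(r)\le C\big(r^dj(r)\big)^\delta h(r)^{1-\delta}.
\]
\end{corollary}

\begin{proof}
Isotropy gives (H1), (H3) and $a=K$. For $s\le r/4$, monotonicity gives $j_s(z)\le j(|z|-r/4)\lesssim j_r(z)$, so (H2) holds. The first displayed condition makes the values of $j(|\cdot|)$ comparable on each ball $B(z,r)$ with $|z|\ge2r$. This gives (H4), and then the second condition gives (H5).

Conversely, assume (H1)--(H5). Since $\nu(B(2re,r))\lesssim r^dj(r)$, (H5) gives the second condition. If $\theta(r)$ is small enough, Lemma \ref{l:basic}(a) applies at scale $r/4$. For $t\ge r$ it gives
\[
j(t)\le j_{r/4}((t-r/4)e)\lesssim j_{r/4}((t+5r/4)e)\le j(t+r).\qedhere
\]
\end{proof}

\subsection{Symmetrization and independent sums}

\begin{corollary}
If $X$ satisfies $\EHI$ and $X'$ is an independent copy of $X$, then $X-X'$ satisfies $\EHI$.
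\end{corollary}

\begin{proof}
Passing to $X-X'$ doubles $\Sigma$ and $h$ and leaves $\theta$ unchanged. It replaces $a$ by $2K$, and $j_r(z)$ by $j_r(z)+j_r(-z)$. So (H1), (H2), (H4) and (H5) are inherited, and (H3) holds by symmetry.
\end{proof}

The converse is false for $d\ge2$. By Corollary \ref{c:stable}, the strictly $\frac12$-stable process with $\nu(dy)=|y|^{-d-1/2}\one_{\{y_1>0\}}dy$ fails $\EHI$, although its symmetrization is an isotropic stable process. Our last example shows that general independent sums do not preserve $\EHI$.

\begin{example}
On $\R^2$, let $X^{(1)}$ have independent, identically distributed, symmetric $\frac32$-stable coordinates. Let $X^{(2)}$ be an independent isotropic Cauchy process. They satisfy \eqref{e:M} with $\gamma=1$ and $\gamma=2$ respectively, so both satisfy $\EHI$. For $X^{(1)}+X^{(2)}$, with $r\ge2$ and $z=r^2e_1$, we have
\[
h(r)\asymp r^{-1},\qquad j_1(z)\asymp r^{-5},\qquad j_r(z)\asymp r^{-6}.
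\]
Thus $j_1(z)/j_r(z)\asymp h(1)/h(r)\to\infty$, and (H2) fails for every $\delta>0$. Hence the sum does not satisfy $\EHI$.
\end{example}

\end{document}
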